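\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{paralist}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\begin{document}

\title[Compact center laminations]{Coherence and bounded volume for compact center laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 2020: 37D30, 57R30, 37B05.}
\thanks{Keywords: partial hyperbolicity, compact foliation, lamination, dynamical coherence, equicontinuity, sensitivity}

\begin{abstract}
We prove that a partially hyperbolic diffeomorphism with an invariant center foliation by compact leaves is dynamically coherent, and that the volume of the leaves is bounded. This answers a question of Pugh with no assumption on the dimensions of the invariant bundles or on the integrability of their sums. The bound holds more generally for center laminations of locally maximal sets, and an example shows that local maximality cannot be omitted.
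\end{abstract}

\maketitle

\section{Introduction}

Partial hyperbolicity comes in several versions. We will use the pointwise one, for a $C^1$ diffeomorphism $f$ of a closed connected Riemannian manifold $M$.

\begin{definition}[Center lamination]\label{d:ph}
A compact invariant set $\Lambda\subset M$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $T_\Lambda M=E^s\oplus E^c\oplus E^u$ into non-zero subbundles and an integer $N\geq1$ such that
\[
\|df^Nv^s\|<\min\{1,\|df^Nv^c\|\},\qquad \|df^Nv^u\|>\max\{1,\|df^Nv^c\|\}
\]
for all $x\in\Lambda$ and unit vectors $v^\sigma\in E^\sigma_x$. A \emph{center lamination} is a foliated space structure on $\Lambda$ whose leaves are $C^1$ immersed submanifolds of $M$, tangent to $E^c$ and permuted by $f$. When $\Lambda=M$ we call it a \emph{center foliation}.
\end{definition}

A lamination is called \emph{compact} if all its leaves are compact, and \emph{uniformly compact} if, in addition, their volumes are bounded. For foliations of closed manifolds, uniform compactness is equivalent to the leaves being compact with finite holonomy~\cite{Ep76}. Compact foliations of codimension at most two are uniformly compact~\cite{Ep72,EMS}, but this fails in general (see also~\cite{EV}).

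\begin{theorem}[Sullivan~\cite{Su}]
Some closed $5$-manifold carries a smooth foliation by circles of unbounded length.
\end{theorem}

Pugh asked whether the volume of the leaves is bounded for every compact center foliation (see~\cite{HHU07,Go,DM}); the positive answer is recorded as a conjecture in~\cite{BB}. The structure theory of these systems depends on that bound. Recall that $f$ is \emph{dynamically coherent} if $E^s\oplus E^c$ and $E^c\oplus E^u$ are tangent to invariant foliations.

\begin{theorem}[Bohnet--Bonatti~\cite{BB}]\label{t:bb}
If $f$ has a uniformly compact center foliation, then $f$ is dynamically coherent, and the center foliation is plaque expansive and $C^1$ structurally stable in the sense of~\cite{HPS}.
\end{theorem}

Several cases of Pugh's question have been answered. Gogolev~\cite{Go}, working with a uniquely integrable center bundle, obtained the bound when $\dim E^c=1$ and $\dim E^s,\dim E^u\leq2$. Carrasco~\cite{Ca} obtained it for dynamically coherent diffeomorphisms whose periodic center leaves have finite holonomy, which covers complete center foliations and Lyapunov stable centers; see also~\cite{Ca2} for foliations by circles. De Martino and Martinchich~\cite{DM} obtained it for dynamically coherent diffeomorphisms with $\dim E^u=1$. Thus coherence is a hypothesis in the last two works, while Theorem~\ref{t:bb} provides it only once the volume is known to be bounded. The difficulty is that $E^c$ need not be uniquely integrable~\cite{HHU16}: a priori, a center leaf could leave the stable manifold of another leaf tangentially.

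The aim of this paper is to derive both coherence and the volume bound from compactness of the leaves alone. We do not need an ambient foliation either. Recall that $\Lambda$ is \emph{locally maximal} if $\Lambda=\bigcap_{n\in\mathbb Z}f^n(U)$ for some neighborhood $U$ of $\Lambda$. Examples are $M$ itself and attractors with a trapping neighborhood.

\begin{theorem}\label{t:volume}
Every compact center lamination of a locally maximal partially hyperbolic set is uniformly compact.
\end{theorem}

Write $W^s(L)$ and $W^u(L)$ for the unions of the strong stable and strong unstable manifolds through the points of a leaf $L$.

\begin{theorem}\label{t:coherence}
Under the same hypotheses, $W^s(L)\cap\Lambda$ and $W^u(L)\cap\Lambda$ are unions of leaves, for every leaf $L$.
\end{theorem}

For $\Lambda=M$ we obtain the conjecture, together with its known consequences.

\begin{corollary}\label{c:pugh}
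Let $f$ be a partially hyperbolic $C^1$ diffeomorphism with a compact center foliation.
\begin{enumerate}[(i)]
\item The leaves have bounded volume and finite holonomy.
\item The map $f$ is dynamically coherent, the foliation is plaque expansive, and every diffeomorphism $C^1$-close to $f$ also has a compact center foliation.
\item If $E^u$ is one-dimensional and orientable, then the leaf space is a torus, and the induced map is conjugate to a hyperbolic automorphism.
\end{enumerate}
\end{corollary}

Our starting point is an idea of Barral Lij\'o~\cite{BL}. For a compactly generated pseudogroup, either the maps defined near a given point all extend to one ball, or they separate arbitrarily close points by a definite amount~\cite[Prop.~3.14]{BL}. This gives an Auslander--Yorke dichotomy between equicontinuity and sensitivity~\cite[Thm.~1.10]{BL}. Following that idea, we study the equicontinuity of the holonomy before its finiteness. In Section~\ref{ss:sensitivity} we prove a version of the dichotomy with one sensitivity constant for all invariant subsets, and we use it to climb Epstein's hierarchy of bad sets~\cite{Ep72}. This hierarchy was already applied to center foliations in~\cite{Ca}.

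That argument needs coherence, which we establish in Section~\ref{ss:counting} by a counting argument: the leaves of an open set cannot all grow without bound while they converge to a uniformly compact attractor. The two arguments are combined by an induction over attractors and repellers. These sets are not manifolds, so Montgomery's theorem on pointwise periodic maps, used in~\cite{Ep76,Ca}, is not available; Section~\ref{ss:degree} replaces it with a dynamical argument.

In Section~\ref{s:example} we show that the hypotheses of Theorem~\ref{t:volume} are needed.

\begin{theorem}\label{t:example}
There is a $C^\infty$ diffeomorphism of $\mathbb S^4$ with partially hyperbolic sets $\Lambda_1\subset\Lambda_0$ carrying one-dimensional center laminations, such that
\begin{itemize}
\item all leaves of $\Lambda_1$ are circles, and their lengths are unbounded;
\item $\Lambda_0$ is locally maximal, and its compact leaves are dense and have unbounded length.
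\end{itemize}
\end{theorem}

Pugh also asked whether every diffeomorphism with a compact center foliation fibers over an Anosov diffeomorphism after passing to a finite cover. Beyond Corollary~\ref{c:pugh}(iii), we leave this second question open.

\section{Preliminaries}\label{s:preliminaries}

Until Section~\ref{s:example}, $\Lambda$ is a locally maximal partially hyperbolic set with a compact center lamination. Every statement has a counterpart obtained by exchanging $f$ with $f^{-1}$ and $s$ with $u$, which we use freely.

\subsection{Compact leaves}

Let $W^s(x)$ and $W^u(x)$ be the strong stable and unstable manifolds of $x\in\Lambda$, and let $L_x=W^c(x)$ be its leaf. For $\sigma\in\{s,c,u\}$, let $d^\sigma$ be the intrinsic distance along the manifolds $W^\sigma$, taken to be infinite between different ones. Let $W^\sigma_R(x)$ be the closed $d^\sigma$-ball. The distance of $M$ is $d$. Discs in these manifolds vary continuously in the $C^1$ topology, which gives the following standard facts.
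\begin{enumerate}
\item[(F1)] For every $R$, the set $\{(x,y)\in\Lambda^2\mid d^\sigma(x,y)\leq R\}$ is compact. If $\sigma=s$ or $u$, then $d^\sigma$ is continuous on it.
\item[(F2)] If $x_i\to x$ and $d^c(x,x')<R$, then there are $x_i'\to x'$ with $d^c(x_i,x_i')<R$.
\item[(F3)] Given $R,\epsilon>0$, the number of $d^\sigma$-balls of radius $\epsilon$ needed to cover $W^\sigma_R(x)$ is bounded independently of $x$. Center balls of a fixed radius have volume bounded away from $0$ and $\infty$.
\end{enumerate}

A set is \emph{saturated} if it is a union of leaves. Let $|L|$ be the $d^c$-diameter of a leaf $L$. A saturated set \emph{has bounded leaves} if these diameters are bounded; by (F3), it is equivalent to bound the volumes. The \emph{bad set} $B(Y)$ of a compact saturated set $Y$ consists of the points near which $y\mapsto|L_y|$ is unbounded on $Y$.

\begin{lemma}[cf.~\cite{Ep72,EMS}]\label{l:bad}
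The set $B(Y)$ is closed, saturated and nowhere dense in $Y$. It is invariant if $Y$ is, and it is empty if and only if $Y$ has bounded leaves.
\end{lemma}

\begin{proof}
By (F1) and (F2), the sets $\{y\in Y: |L_y|\leq R\}$ are closed. By Baire's theorem, the union of their interiors in $Y$ is dense, and $B(Y)$ is the complement of this union. Saturation follows from (F2), invariance from the fact that $f^{\pm1}$ are Lipschitz along the leaves, and the last assertion from compactness.
\end{proof}

A \emph{center path} is a continuous map from $[0,1]$ to a leaf. Leaves are embedded, so such a path is also continuous for $d^c$. Two paths $\alpha,\beta$ are \emph{$\epsilon$-close} if $d(\alpha(t),\beta(t))\leq\epsilon$ for all $t$.

\subsection{Links}

By~\cite[Thm.~6.1]{HPS}, the local strong stable manifolds through a center plaque are disjoint and fill out a $C^1$ disc, which is tangent to $E^s\oplus E^c$ along the plaque. These discs have uniform size and uniformly continuous tangent planes. Their transversality to the local strong unstable manifolds has the following well-known consequence, which requires no coherence.

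\begin{lemma}\label{l:links}
There are $r_0>0$ and $\kappa\geq1$ such that, for all $x,y\in\Lambda$:
\begin{enumerate}[(i)]
\item there is at most one pair $(p,q)\in M\times L_y$ such that $d^u(x,p)$, $d^s(p,q)$ and $d^c(q,y)$ are at most $r_0$;
\item if $\kappa d(x,y)\leq r_0$, then this pair exists, belongs to $\Lambda^2$ and depends continuously on $(x,y)$, and the three distances are at most $\kappa d(x,y)$.
\end{enumerate}
The same holds with $s$ and $u$ exchanged.
\end{lemma}

Here $p\in\Lambda$ because its backward orbit stays near that of $x$ and its forward orbit stays near that of $q$. This is our only use of local maximality.

We call $(p,q)$ the \emph{$u$-link} of $(x,y)$ and write $p=[x,y]^u$. The \emph{$s$-link} and the point $[x,y]^s\in W^s(x)$ are defined symmetrically. By uniqueness, the $u$-link does not change when $y$ moves a little in its leaf, or $x$ in its unstable manifold. Uniqueness also gives
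\begin{equation}\label{e:compare}
d^\sigma(x,y)\leq r_0\quad\Longrightarrow\quad d^\sigma(x,y)\leq\kappa d(x,y).
\end{equation}

Replace $f$ by a positive power, so that $f$ contracts $d^s$ and $f^{-1}$ contracts $d^u$ by a factor $\lambda$ with $\kappa\lambda\leq1/2$. We write $O(t)$ for a quantity bounded by $Ct$, where $C$ depends only on $\kappa$ and on the Lipschitz constants of $f^{\pm1}$. Only finitely many such constants will occur. We fix $\rho>0$ so that all quantities $O(\rho)$ below are less than $r_0/\kappa$, and then $r>0$ so that all quantities $O(r)$ are less than $\rho/2$. By~\eqref{e:compare} and continuity, a center path of diameter $t\leq\rho$ has $d^c$-diameter at most $\kappa t$.

Let $k(x)$ be the least number of center balls of radius $r$ that cover $L_x$. A saturated set has bounded leaves exactly when $k$ is bounded on it.

\begin{lemma}\label{l:transport}
Let $x,y\in\Lambda$ and $n\geq0$ satisfy $d(f^jx,f^jy)\leq\rho$ for $0\leq j\leq n$.
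\begin{enumerate}[(i)]
\item The map $f^n$ sends the $u$-link of $(x,y)$ to that of $(f^nx,f^ny)$.
\item Let $\alpha$ be a center path from $x$, and let $\beta,\beta'$ be center paths from $y$. Suppose that $\beta$ is $\rho$-close to $\alpha$ and $f^n\beta'$ is $\rho$-close to $f^n\alpha$. Then, for every $t$, $f^n$ sends the $u$-link of $(\alpha(t),\beta(t))$ to that of $(f^n\alpha(t),f^n\beta'(t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
After one iteration the three distances of a link are still $O(\rho)$, so (i) follows from uniqueness by induction.

For (ii), let $(p(t),q(t))$ be the first link, and let $(p'(t),q'(t))$ be the image of the second one by $f^{-n}$. The set of $t$ where they agree is closed, and contains $0$ by (i). The functions $d^u(\alpha,p')$ and $d^s(p',q')$ are continuous by (F1). So is $d^c(q',\beta)$, because both paths lie in $L_y$. These functions are less than $r_0$ wherever the links agree, so uniqueness shows that the set is also open.
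\end{proof}

\subsection{Product sets and attractors}

\begin{definition}
A \emph{product set} is a non-empty compact invariant saturated set $X\subset\Lambda$ that contains $[x,y]^u$ and $[x,y]^s$ whenever $x,y\in X$ and $\kappa d(x,y)\leq r_0$. An \emph{attractor of $X$} is a non-empty compact invariant saturated set $A\subset X$ such that $W^u(a)\cap X\subset A$ for all $a\in A$. It is \emph{proper} if $A\neq X$. \emph{Repellers} are defined using $W^s$.
\end{definition}

\begin{lemma}\label{l:attractor}
Let $A$ be an attractor of a product set $X$, and let $x\in X$.
\begin{enumerate}[(i)]
\item If $a\in A$ and $\kappa d(x,a)\leq r_0$, then $[x,a]^s\in A$. In particular, $A$ is a product set.
\item If $\kappa d(f^{-n}x,A)\leq r_0$ for all $n\geq0$, then $x\in A$.
\end{enumerate}
Moreover, there is no infinite sequence of product sets $X_0\supset X_1\supset\cdots$ in which each term is a proper attractor or repeller of the preceding one.
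\end{lemma}

\begin{proof}
The point $[x,a]^s\in X$ lies on the unstable manifold of a point of $L_a$, which gives (i). In (ii), each $f^{-n}x$ is at stable distance at most $r_0$ from a point of $A$, so $d(x,A)\leq\lambda^nr_0$ for all $n$. Given a sequence as in the statement, (ii) yields $x_i\in X_i$ with $d(x_i,X_{i+1})>r_0/\kappa$. These points are $r_0/\kappa$-separated, contradicting compactness.
\end{proof}

\begin{lemma}\label{l:closure}
Let $I$ be a non-empty invariant saturated subset of a product set $X$. If there is $\epsilon>0$ with $W^u_\epsilon(x)\cap X\subset I$ for all $x\in I$, then $\overline I$ is an attractor of $X$.
\end{lemma}

\begin{proof}
By invariance, $W^u(x)\cap X\subset I$ for $x\in I$. If $x_i\in I$ converge to $x$ and $y\in W^u_r(x)\cap X$, then the points $[x_i,y]^u\in I$ converge to $y$. Invariance now gives $W^u(x)\cap X\subset\overline I$. Finally, $\overline I$ is saturated by (F2).
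\end{proof}

Call $V\subset X$ \emph{admissible} if it is non-empty, saturated, open in $X$, and has bounded leaves. The admissible sets cover $X\setminus B(X)$. By (F1), the saturation of a compact subset of $V$ is compact. Put
\[
\omega(K)=\bigcap_{m\geq0}\overline{\bigcup_{n\geq m}f^nK},\qquad
A(V)=\overline{\bigcup\{\omega(K)\mid K\subset V\ \text{compact}\}}.
\]

\begin{lemma}\label{l:AV}
If $V$ is admissible, then $A(V)$ is an attractor of $X$.
\end{lemma}

\begin{proof}
The union $I$ of the sets $\omega(K)$ is invariant, and it is saturated by (F2). Let $x=\lim f^{n_i}z_i$ with $z_i\in K$ and $n_i\to\infty$, and let $y\in W^u_r(x)\cap X$. The points $y_i=[f^{n_i}z_i,y]^u\in X$ converge to $y$, and $d(f^{-n_i}y_i,z_i)\to0$. So $y\in\omega(K')$ for a compact neighborhood $K'$ of $K$ in $V$, and Lemma~\ref{l:closure} applies.
\end{proof}

\subsection{Coherence}

For nearby points, write $x\sim^sy$ if $[x,y]^u=x$; that is, if $x$ lies on the local stable manifold of a point of the plaque of $y$. Define $\sim^u$ symmetrically. Thus $[x,y]^u$ is the only point $p$ of the local unstable manifold of $x$ with $p\sim^sy$. We also have
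\begin{equation}\label{e:plaque}
x\sim^sy\quad\text{and}\quad x\sim^uy\quad\Longrightarrow\quad d^c(x,y)\leq\kappa d(x,y).
\end{equation}
Indeed, if $(x,q)$ and $(x,q')$ are the $u$-link and the $s$-link of $(x,y)$, then $(x,q)$ and $(q',q')$ are both $u$-links of $(q',y)$, so $x=q'$.

\begin{definition}\label{d:coherent}
A product set $X$ is \emph{$s$-coherent} if $x'\sim^sy$ whenever $x,y\in X$, $d^s(x,y)<\rho/2$ and $d^c(x,x')<\rho/2$. It is \emph{coherent} if it is $s$-coherent and $u$-coherent.
\end{definition}

\begin{lemma}\label{l:coherent}
Let $X$ be coherent. Then $\sim^s$ and $\sim^u$ are equivalence relations on every subset of $X$ of diameter $O(r)$. If $\alpha,\beta$ are $O(r)$-close center paths in $X$, then $[\alpha,\beta]^u$ and $[\alpha,\beta]^s$ are center paths.
\end{lemma}

\begin{proof}
The relation $x\sim^sy$ always survives small moves of $y$ in its leaf and of $x$ in its stable manifold. By coherence, it also survives small moves of $x$ in its leaf. Let $x\sim^sy$, with link $(x,q)$. Then $q\sim^sx$, whence $y\sim^sx$. If also $y\sim^sz$, then $q\sim^sz$, whence $x\sim^sz$.

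Let $\gamma=[\alpha,\beta]^u$. For $t'$ near $t$ we have
\[
\gamma(t)\sim^s\beta(t)\sim^s\beta(t')\sim^s\gamma(t'),\qquad
\gamma(t)\sim^u\alpha(t)\sim^u\alpha(t')\sim^u\gamma(t').
\]
So $\gamma$ stays in one leaf by~\eqref{e:plaque}.
\end{proof}

\section{Holonomy dynamics}

\subsection{Equicontinuous sets}

We measure the holonomy along all paths at once. The following function plays a role similar to the distance on holonomy covers in~\cite{BB}, but it makes sense for infinite holonomy.

\begin{definition}
For $x,y\in\Lambda$, let $D(x,y)$ be the infimum of the numbers $\epsilon>0$ such that every center path from $x$ is $\epsilon$-close to some center path from $y$. A compact set $Y\subset\Lambda$, saturated or not, is \emph{equicontinuous} if $D(x,y_i)\to0$ whenever $y_i\to x$ in $Y$.
\end{definition}

Clearly, $D$ satisfies the triangle inequality and $d\leq D$. Also $D\leq d^c$, since a geodesic of the leaf can be prepended to a path and run in an arbitrarily short time. For sets $S_i$ and a compact set $S$, we write $S_i\to S$ if $\sup_{z\in S_i}d(z,S)\to0$.

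\begin{lemma}\label{l:D}
Let $0<\epsilon\leq r$.
\begin{enumerate}[(i)]
\item If $D(x,y)<\epsilon$, then $D(y,x)=O(\epsilon)$.
\item If $D(x,y_i)<\epsilon$ and $y_i\to y$, then $D(x,y)=O(\epsilon)$.
\item If $y_i\to x$ and $L_{y_i}\to L_x$, then $D(y_i,x)$ and $D(x,y_i)$ tend to $0$. This applies whenever $y_i\to x$ and $|L_{y_i}|$ is bounded.
\item For every $m$ there is $\eta>0$ with the following property. If $d(x,y)<\eta$, then every center path from $x$ made of $m$ pieces of diameter at most $\rho$ is $\epsilon$-close to a center path from $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose first that $\alpha,\beta$ are $\rho$-close center paths from $x,y$. There is a center path $\beta'$ from $y$ that is $\epsilon$-close to $\alpha$. By Lemma~\ref{l:transport}(ii) with $n=0$, the $u$-link $(p,q)$ of $(\alpha(t),\beta(t))$ is that of $(\alpha(t),\beta'(t))$, so
\begin{equation}\label{e:rigid}
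d(\alpha(t),q)\leq2\kappa\epsilon.
\end{equation}
Now let $\beta$ be any center path from $y$, cut at times $t_j$ into pieces of diameter at most $\epsilon$. We build a center path $\alpha$ from $x$, piece by piece, with $d(\alpha(t_j),\beta(t_j))\leq2\kappa\epsilon$. Define $\alpha(t_{j+1})$ so that the $s$-link of $(\beta(t_{j+1}),\alpha(t_j))$ is $(p,\alpha(t_{j+1}))$, and join $\alpha(t_j)$ to it by a center geodesic of length $O(\epsilon)$. The paths are then $O(\epsilon)$-close up to time $t_{j+1}$. The $u$-link of $(\alpha(t_{j+1}),\beta(t_{j+1}))$ is $(p,\beta(t_{j+1}))$, so~\eqref{e:rigid} completes the induction.

(ii) Cut a center path $\alpha$ from $x$ at times $t_j$ into pieces of diameter at most $\epsilon$. Let $\beta_i$ be a center path from $y_i$ that is $\epsilon$-close to $\alpha$. Then $d^c(\beta_i(t_j),\beta_i(t_{j+1}))\leq3\kappa\epsilon$. Take limits of these finitely many points along a subsequence. By (F1), they can be joined by center geodesics to form a path from $y$ that is $O(\epsilon)$-close to $\alpha$.

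(iii) Let $\pi$ be a continuous retraction of a neighborhood of $L_x$ onto $L_x$. Composing paths with $\pi$ shows that $D(y_i,\pi y_i)\to0$. Since $d^c(\pi y_i,x)\to0$, we get $D(y_i,x)\to0$, and (i) gives the other limit. The last assertion follows from (F1).

(iv) By induction it is enough to treat one piece $\alpha$. The $u$-link of $(\alpha(t),x)$ is $(\alpha(t),\alpha(t))$. By uniform continuity of links, the second entry of the $u$-link of $(\alpha(t),y)$ is a center path that approaches $\alpha$ uniformly as $d(x,y)\to0$. Prepend to it a short center geodesic from $y$.
\end{proof}

By (i) and compactness, if $Y$ is equicontinuous, then $D(x,y)\to0$ uniformly as $d(x,y)\to0$ in $Y$ (cf.~\cite[Lem.~3.15]{BL}). By (iii), compact saturated sets with bounded leaves are equicontinuous.

\subsection{Asymptotic pairs}

Write $x\approx y$ if $y\in W^s(x)\cap\Lambda$ and $\liminf_{n\to\infty}D(f^nx,f^ny)=0$. The next lemma is a pointwise form of the mechanism behind the coherence theorem of~\cite{BB}.

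\begin{lemma}\label{l:asymptotic}
Let $x\approx y$.
\begin{enumerate}[(i)]
\item If $d^s(x,y)\leq\rho$ and $\alpha,\beta$ are $\rho$-close center paths from $x,y$, then $\alpha(t)\sim^s\beta(t)$ for all $t$.
\item We have $D(f^nx,f^ny)\to0$. Hence $\approx$ is an equivalence relation.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For infinitely many $n$, there is a center path $\beta'$ from $y$ such that $f^n\beta'$ is $\rho$-close to $f^n\alpha$. For these $n$, Lemma~\ref{l:transport} gives $d^u(\alpha(t),[\alpha(t),\beta(t)]^u)\leq\lambda^nr_0$.

(ii) After iterating, we may assume that $d^s(x,y)$ and $D(x,y)$ are less than $r$. Given a center path $\alpha$ from $x$, choose an $r$-close center path $\beta$ from $y$. By (i), their $u$-links have the form $(\alpha(t),q(t))$, where $q$ is a center path from $y$ and $d^s(\alpha,q)\leq\kappa r$. Therefore $D(f^nx,f^ny)\leq\lambda^n\kappa r$.
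\end{proof}

Taking $\alpha$ to be a short geodesic and $\beta$ constant in (i), we see that the condition in Definition~\ref{d:coherent} holds whenever $x\approx y$.

\begin{corollary}\label{c:eqcoherent}
Every equicontinuous product set is coherent.
\end{corollary}

\subsection{Leaves converging to an attractor}\label{ss:counting}

Lemma~\ref{l:asymptotic} gives coherence along orbits whose leaves return to a bounded size. It says nothing about an open set of leaves that grow without bound, and we now exclude this possibility. We will count the center-unstable plaques that such a set produces near a given point. Their number grows no faster than an unstable disc does, whereas large leaves would produce arbitrarily many of them for each unit piece of that disc.

\begin{proposition}\label{p:counting}
Let $V$ be an admissible subset of a product set $X$, and suppose that $A(V)$ has bounded leaves. Then there are a compact saturated set $K_1\subset V$, leaves $L_i\subset K_1$ and integers $n_i\to\infty$ such that $|f^{n_i}L_i|$ is bounded.
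\end{proposition}

\begin{proof}
Suppose not. The product set $A=A(V)$ is equicontinuous, hence coherent. Fix $\delta>0$ so that all quantities $O(\delta)$ in this proof are less than $r$, and $D(a,a')<r$ for $a,a'\in A$ with $d(a,a')=O(\delta)$. Let $F\subset A$ be a finite $\delta$-dense set.

Choose a compact set $K_0\subset V$ with $d(a,\omega(K_0))<\delta$ for every $a\in F$, and a compact saturated neighborhood $K_1$ of $K_0$ in $V$. For each $a\in F$ there are a large integer $m_a$ and a point $z_a\in f^{m_a}K_0$ such that
\[
d(z_a,a)<\delta,\qquad W^u_r(z_a)\cap X\subset f^{m_a}K_1,
\]
and $f^nK_1$ lies within $\delta$ of $A$ for all $n\geq m_a$. The set $K=\bigcup_{a\in F}f^{m_a}K_1$ is compact and saturated, and has bounded leaves. Each point of $f^nK$, $n\geq0$, is within $2\delta$ of $F$. Moreover,
\begin{equation}\label{e:large}
f^nK\to A\qquad\text{and}\qquad\inf_{w\in K}|f^nL_w|\to\infty.
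\end{equation}
Let $k_0$ bound the function $k$ on $K\cup A$, and fix a cover of each leaf of $K\cup A$ by at most $k_0$ center balls of radius $r$. Since $K$ is equicontinuous, it has a finite partition $\mathcal Q$ such that $D(y,y')<r$ whenever $y,y'$ lie in the same element.

For $a,b\in F$ and $n\geq0$, put
\[
M_n(a,b)=\{\,q\in A\mid d(q,a)\leq6\kappa\delta,\ q\sim^ua,\ d^s(f^nq,b)\leq6\kappa\delta\,\},
\]
and let $G_n=\max_{a,b}\#M_n(a,b)$.

\begin{claim}\label{cl:lower}
There is $c>0$ with the following property. For every $n$, there are $a_0\in F$ and a non-empty finite set $W\subset W^u_r(z_{a_0})\cap X$ such that $\#W\geq cG_n$ and $f^nW$ is $3\kappa r$-separated for $d^u$.
\end{claim}

Choose $a_0,b$ with $\#M_n(a_0,b)=G_n$. If $G_n=0$, take $W=\{z_{a_0}\}$. Otherwise, for $q\in M_n(a_0,b)$, let $(w(q),\tilde q)$ be the $u$-link of $(z_{a_0},q)$. Suppose that $q,q'\in M_n(a_0,b)$ satisfy $d^u(f^nw(q),f^nw(q'))\leq\delta$. Then
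\[
d(f^j\tilde q',f^j\tilde q)=O(\delta)\qquad\text{for }0\leq j\leq n,
\]
and in particular $D(f^n\tilde q',f^n\tilde q)<r$. Let $\alpha$ be a shortest center geodesic from $\tilde q'$ to $q'$, let $\beta$ be the constant path at $\tilde q$, and choose a center path $\beta'$ from $\tilde q$ with $f^n\beta'$ $r$-close to $f^n\alpha$. By Lemma~\ref{l:transport}, the point $p=[q',\tilde q]^u\in A$ satisfies
\[
d^u(f^nq',f^np)\leq\kappa r.
\]
We have $p\sim^s\tilde q$ and $p\sim^uq'\sim^ua_0\sim^uq\sim^u\tilde q$. Coherence of $A$ and~\eqref{e:plaque} yield $p\in L_q$. Thus $(f^nq',f^np)$ is the $s$-link of $(b,f^np)$, and it is determined by any of the $k_0$ balls covering $f^nL_q$ that contains $f^np$. For a given $q$, there are therefore at most $k_0$ possibilities for $q'$.

So each unstable ball of radius $\delta/2$ contains $f^nw(q)$ for at most $k_0$ values of $q$. By (F3), $G_n$ is finite, and there is a similar bound, independent of $n$, for balls of radius $3\kappa r$. A maximal $3\kappa r$-separated subset of the points $f^nw(q)$ proves Claim~\ref{cl:lower}.

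Now fix an integer
\begin{equation}\label{e:J}
J>k_0^2\,(\#\mathcal Q)\,(\#F)^2/c,
\end{equation}
let $n$ be large, and take $a_0$ and $W\subset K$ from Claim~\ref{cl:lower}. By~\eqref{e:large}, for each $w\in W$ we can choose $J$ points in $W^c_{Jr_0}(f^nw)$ with mutual center distances at least $r_0$. For each such point $e$, choose $b\in F$ within $2\delta$ of $e$, and write the $s$-link of $(b,e)$ as $(f^nv,f^ny)$. Thus $v\in X$ and $y\in L_w$. We call $(w,y)$ a \emph{marked pair}. For a fixed $w$, the $J$ points $f^ny$ have mutual center distances at least $r_0/2$, so there are $J\cdot\#W$ marked pairs.

Choose also $a\in F$ within $2\delta$ of $y$. Since $d(v,y)\leq\lambda^nr_0\leq\delta$, the point $q=[v,a]^s$ satisfies $d^s(v,q)\leq3\kappa\delta$. It belongs to $A$ by Lemma~\ref{l:attractor}(i), and so $q\in M_n(a,b)$. Give the marked pair the \emph{label} $(Q,a,b,q)$, where $y\in Q\in\mathcal Q$.

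\begin{claim}\label{cl:upper}
If $n$ is large, then each label is carried by at most $k_0^2$ marked pairs.
\end{claim}

Let $(w,y)$ and $(w',y')$ have the same label, and let $v,v'$ be the corresponding points. Then $d^s(v,v')\leq6\kappa\delta$, while $d^u(f^ny,f^nv)$ and $d^u(f^ny',f^nv')$ are at most $2\kappa\delta$. Hence
\begin{equation}\label{e:bowen}
d(f^jy,f^jy')=O(\delta)\qquad\text{for }0\leq j\leq n.
\end{equation}
Suppose that $w=w'$ and that $y,y'$ lie in the same ball of the cover of $L_w$. The $u$-link of $(y,y')$ is then $(y,y)$. Lemma~\ref{l:transport}(i) gives $d^c(f^ny,f^ny')=O(\delta)$, so $y=y'$. Thus at most $k_0$ pairs with this label have a given first entry.

It remains to fix $(w',y')$ and bound the number of possible $w$. Let $\alpha$ be a center path from $y$ to $w$ such that $f^n\alpha$ has length at most $(J+1)r_0$. Since $y,y'\in Q$, there is a center path $\beta$ from $y'$ that is $r$-close to $\alpha$.

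We also need a path that follows $\alpha$ at time $n$. Cut $f^n\alpha$ into $m$ pieces of diameter at most $r$, with $m$ independent of $n$. Let $\eta\leq\delta$ be given by Lemma~\ref{l:D}(iv) for $m$ and $\epsilon=r/8$. For $n$ large, \eqref{e:large} gives $a_1,a_2\in A$ at distance less than $\eta$ from $f^ny,f^ny'$, respectively, and $D(a_1,a_2)<r$ by~\eqref{e:bowen}. So $f^n\alpha$ is $r/8$-close to a center path from $a_1$, which is $r$-close to a center path from $a_2$. The latter has $m$ pieces of diameter at most $4r$, so it is $r/8$-close to a center path $f^n\beta'$ from $f^ny'$.

Lemma~\ref{l:transport} now shows that $p=[w,\beta(1)]^u$ satisfies
\[
d^u(f^nw,f^np)\leq5\kappa r/4.
\]
Since $f^nW$ is $3\kappa r$-separated, $p$ determines $w$. On the other hand, $p=[z_{a_0},\beta(1)]^u$ is determined by any ball of the cover of $L_{w'}$ that contains $\beta(1)$. Hence there are at most $k_0$ possibilities for $w$, proving Claim~\ref{cl:upper}.

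There are at most $(\#\mathcal Q)(\#F)^2G_n$ labels. The two claims give
\[
J\cdot\#W\leq k_0^2\,(\#\mathcal Q)(\#F)^2G_n\leq k_0^2\,(\#\mathcal Q)(\#F)^2\,\#W/c,
\]
contradicting~\eqref{e:J}.
\end{proof}

\begin{proposition}\label{p:coherent}
If all proper attractors of a product set $X$ have bounded leaves, then $X$ is $s$-coherent.
\end{proposition}

\begin{proof}
Call $x\in X$ \emph{regular} if $\omega(x)\not\subset B(X)$, or if $x\approx a$ for some point $a$ of a proper attractor of $X$.

Two regular points $x,y$ on the same stable manifold satisfy $x\approx y$. Indeed, if $\omega(x)=\omega(y)$ is not contained in $B(X)$, this follows from Lemma~\ref{l:D}(iii). Otherwise $x\approx a$ and $y\approx a'$, where $a,a'$ lie in a union of two proper attractors. That union is equicontinuous, so $a\approx a'$, and Lemma~\ref{l:asymptotic}(ii) gives $x\approx y$.

\begin{claim}\label{cl:residual}
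The set of regular points is residual in $X$.
\end{claim}

Let $U_1$ be the union of the admissible sets $V$ with $A(V)\neq X$, and let $U_2=X\setminus(B(X)\cup\overline{U_1})$. Both sets are open and saturated, and their union is dense.

Fix an admissible set $V_0$ whose closure misses $B(X)$. Every admissible $V\subset U_2$ has $A(V)=X$, so $f^nV$ meets $V_0$ for arbitrarily large $n$. Thus, for every $m$, the open saturated set $\bigcup_{n\geq m}f^{-n}V_0$ is dense in $U_2$. The points in all these sets are regular.

Next let $V$ be admissible with $A=A(V)\neq X$, and put
\[
H_m=\{\,w\in V\mid D(f^nw,a)<1/m\ \text{for some }n\geq m\text{ and }a\in A\,\}.
\]
This set is open by Lemma~\ref{l:D}(iii). To see that it is dense in $V$, let $V'\subset V$ be non-empty and open, and apply Proposition~\ref{p:counting} to the saturation of $V'$. We obtain $w_i\in V'$, lying in a compact subset of $V$, and $n_i\to\infty$ with $|f^{n_i}L_{w_i}|$ bounded. Along a subsequence, $f^{n_i}w_i\to a\in A$, and then $D(f^{n_i}w_i,a)\to0$. So $V'$ meets $H_m$.

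Let $w\in\bigcap_mH_m$. Since $d(f^nw,A)\to0$, Lemma~\ref{l:attractor}(i) gives a point $a_0\in A\cap W^s(w)$. Equicontinuity of $A$ and the definition of $H_m$ then give $w\approx a_0$, so $w$ is regular. Countably many such sets $V$ cover $U_1$, which proves Claim~\ref{cl:residual}.

The space $\Pi=\{(x,y)\in X^2\mid d^s(x,y)<\rho/2\}$ is locally compact by (F1). Its two projections to $X$ are open: if $(x,y)\in\Pi$ and $x_i\to x$ in $X$, then $(x_i,[x_i,y]^s)\to(x,y)$ in $\Pi$. By Claim~\ref{cl:residual} and Baire's theorem, pairs of regular points are dense in $\Pi$.

Given $(x,y)\in\Pi$ and $x'$ with $d^c(x,x')<\rho/2$, take such pairs $(x_i,y_i)\to(x,y)$, and take $x_i'\to x'$ with $d^c(x_i,x_i')<\rho/2$. Lemma~\ref{l:asymptotic}(i) gives $[x_i',y_i]^u=x_i'$, so $[x',y]^u=x'$.
\end{proof}

\subsection{Sensitivity and hyperbolicity}\label{ss:sensitivity}

In this subsection $X$ is a coherent product set. For $x,y\in X$ with $d(x,y)\leq r$, put
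\[
D^u(x,y)=D(x,[x,y]^u),\qquad D^s(x,y)=D(x,[x,y]^s).
\]

\begin{lemma}\label{l:components}
Let $x,y,x'\in X$ and $d(x,y)\leq r$.
\begin{enumerate}[(i)]
\item If $D(x,y)\leq r$, then $D^u(x,y)\leq\kappa D(x,y)$.
\item If $d(x,y)$, $D^u(x,y)$ and $D^s(x,y)$ are less than $\epsilon\leq r$, then $D(x,y)=O(\epsilon)$.
\item If $d(x',fy)\leq r$ and $e:=D(fx,x')+D^u(x',fy)\leq2r$, then $D^u(x,y)\leq e/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ be a center path from $x$. We use Lemma~\ref{l:coherent} throughout.

(i) If a center path $\beta$ from $y$ is $\epsilon$-close to $\alpha$, with $\epsilon\leq 2r$, then $[\alpha,\beta]^u$ is a center path from $[x,y]^u$ that is $\kappa\epsilon$-close to $\alpha$.

(ii) Take center paths $\beta$ from $[x,y]^u$ and $\beta'$ from $[x,y]^s$, both $\epsilon$-close to $\alpha$. The center path $[\beta',\beta]^u$ is $O(\epsilon)$-close to $\alpha$. Its initial point $y'$ satisfies $y'\sim^sy$ and $y'\sim^uy$, so $D(y',y)=O(\epsilon)$ by~\eqref{e:plaque}.

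(iii) Let $p=[x',fy]^u$, so that $D(fx,p)\leq e$. For $e'$ slightly larger than $e$, take a center path $\beta$ from $p$ that is $e'$-close to $f\alpha$. Since $p\sim^sfy$, the center path $[f\alpha,\beta]^u$ starts at $[fx,fy]^u=f[x,y]^u$. Its image by $f^{-1}$ is $\lambda\kappa e'$-close to $\alpha$.
\end{proof}

We obtain the following analogue of the dichotomy in~\cite{BL}. The constant $r$ does not depend on $Y$.

\begin{proposition}\label{p:dichotomy}
Let $Y\subset X$ be compact and invariant. Then either $Y$ is equicontinuous, or there are $\sigma\in\{s,u\}$ and a sequence $y_i\to x$ in $Y$ with $D^\sigma(x,y_i)>r$ for all $i$.
\end{proposition}

\begin{proof}
Let $\theta^\sigma$ be the supremum of $\limsup_iD^\sigma(x,y_i)$ over all convergent sequences $y_i\to x$ in $Y$. If the second alternative fails, then $\theta^u,\theta^s\leq r$. Lemma~\ref{l:components}(iii) with $x'=fx$ gives $\theta^u\leq\theta^u/2$, so $\theta^u=0$. Likewise $\theta^s=0$, and Lemma~\ref{l:components}(ii) shows that $Y$ is equicontinuous.
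\end{proof}

The next lemma follows the classical proof of the shadowing lemma; compare~\cite{BB}.

\begin{lemma}\label{l:shadow}
Let $Z\subset X$ be non-empty, compact, invariant and equicontinuous. For every $\epsilon>0$ there is an arbitrarily small $\eta>0$ with the following property. If $x\in Z$, $y\in X$ and $d(x,y)\leq2\eta$, then $D^u(x,y)<\epsilon$ provided that either
\begin{enumerate}[(i)]
\item $d(f^jy,Z)\leq\eta$ for all $j\geq0$; or,
\item for some $n\geq1$ and $a\in Z$, we have $d(f^jy,Z)\leq\eta$ for $0\leq j\leq n$ and $D(a,f^ny)<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\epsilon'<r$ with $O(\epsilon')<\epsilon$. Take $\eta$ so that $O(\eta)<\epsilon'$, and $D(a,a')\leq\epsilon'$ for $a,a'\in Z$ at distance $O(\eta)$. Let $x_0=x$ and, for $j\geq1$, let $x_j\in Z$ be within $\eta$ of $f^jy$; in case (ii) we stop at $x_n=a$. Then $D(fx_j,x_{j+1})\leq\epsilon'$.

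In case (ii), Lemma~\ref{l:components}(i) gives $D^u(x_n,f^ny)\leq\epsilon'$. Descending induction with Lemma~\ref{l:components}(iii) gives $D^u(x_j,f^jy)\leq\epsilon'$ for all $j\leq n$.

In case (i), put $y_n=f^{-n}[f^ny,x_n]^u\in X$. Then $y_n\to y$, and $d(x_j,f^jy_n)=O(\eta)$ for $0\leq j\leq n$. Since $x_n\sim^sf^ny_n$, we have $D^u(x_n,f^ny_n)=0$. The same induction gives $D(x,[x,y_n]^u)\leq\epsilon'$, and Lemma~\ref{l:D}(ii) yields $D^u(x,y)=O(\epsilon')$.
\end{proof}

\begin{corollary}\label{c:open}
With $Z$ as above, let
\[
Z_\eta=\{\,y\in X\mid d(f^ny,Z)\leq\eta\ \text{for all }n\in\mathbb Z\,\}.
\]
For every $\epsilon>0$ and every small enough $\eta$, the set $Z_\eta$ is equicontinuous, and $D(x,y)<\epsilon$ for all $x\in Z$ and $y\in Z_\eta$ with $d(x,y)\leq2\eta$.
\end{corollary}

\begin{proof}
The inequality follows from Lemma~\ref{l:shadow}(i), applied to $f$ and $f^{-1}$, and Lemma~\ref{l:components}(ii). We may assume $O(\epsilon)<r$. If $y_i\to y$ in $Z_\eta$, then comparison with a point of $Z$ within $\eta$ of $y$ gives $D(y,y_i)=O(\epsilon)$ for large $i$. By Lemma~\ref{l:components}(i), the second alternative of Proposition~\ref{p:dichotomy} fails for $Z_\eta$.
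\end{proof}

\begin{proposition}\label{p:equicontinuous}
Every coherent product set $X$ is equicontinuous.
\end{proposition}

\begin{proof}
Suppose not, and consider the compact invariant saturated subsets of $X$ that are not equicontinuous. The intersection $Z$ of a chain of them is not equicontinuous: for each $\eta>0$, some member of the chain is contained in $Z_\eta$, so Corollary~\ref{c:open} would be contradicted. By Zorn's lemma there is a minimal such set $Y$. From now on let $Z=B(Y)$. It is non-empty by Lemma~\ref{l:D}(iii), and equicontinuous by Lemma~\ref{l:bad} and minimality.

By Proposition~\ref{p:dichotomy} and symmetry, we may assume that $y_i\to x$ in $Y$ and $D^u(x,y_i)>r$. Lemmas~\ref{l:D}(iii) and~\ref{l:components}(i) force $x\in Z$. Let $\eta$ be given by Lemma~\ref{l:shadow} for $\epsilon=r$, and let $\eta'<\eta$ be given by Corollary~\ref{c:open} for $\epsilon=\eta/2$.

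By Lemma~\ref{l:shadow}(i), for large $i$ there is a first $n_i\geq0$ with $d(f^{n_i}y_i,Z)>\eta'$. We have $n_i\to\infty$, and we may assume that $f^{n_i}y_i\to z$. Then $z\in Y\setminus Z$, and $d(f^{-m}z,Z)\leq\eta'$ for all $m\geq1$.

\begin{claim}\label{cl:return}
There are $m\geq1$ and $a\in Z$ such that $D(a,f^{-m}z)<\eta$.
\end{claim}

Suppose first that the backward orbit of $z$ accumulates at some $z'\in Y\setminus Z$. Then $z'\in Z_{\eta'}$, so $D(a,z')<\eta/2$ for some $a\in Z$. Lemma~\ref{l:D}(iii) gives $D(z',f^{-m}z)<\eta/2$ for some $m\geq1$, as required.

Suppose now that $d(f^{-m}z,Z)\to0$. Then $f^{-m}L_z\to Z$. Indeed, if points of these leaves converged along a subsequence to some $z'\in Y\setminus Z$, those leaves would have bounded diameter. They would then converge to $L_{z'}$, which is disjoint from $Z$.

Take $\eta''>0$ with $O(\eta'')\leq\eta'$, and $m_0\geq1$ such that $L=f^{-m_0}L_z$ and all its backward iterates lie within $\eta''$ of $Z$. Cover the compact leaf $L$ by finitely many open center balls $P_j$ of radius $\eta''$, and choose $a_j\in Z$ within $\eta''$ of the center $p_j$ of $P_j$. For $p\in P_j$, the backward orbit of $[p,a_j]^u$ stays $O(\eta'')$-close to that of $p$, and its forward orbit stays $O(\eta'')$-close to that of a point of $L_{a_j}$. Hence $[p,a_j]^u\in Z_{\eta'}$. By Lemma~\ref{l:coherent}, all these points lie in one leaf $Q_j$.

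Choose a sequence of integers $m\to\infty$ along which $f^{-m}[p_j,a_j]^u$ converges, for every $j$, to some $b_j$. Equicontinuity of $Z_{\eta'}$ gives $f^{-m}Q_j\to L_{b_j}$. Since $f^{-1}$ contracts unstable distances, also $f^{-m}P_j\to L_{b_j}$. If two balls $P_j$ meet, their limit leaves share a point and so coincide. As $L$ is connected, $f^{-m}L$ converges to a single leaf. Along a further subsequence, $f^{-m-m_0}z$ converges to a point $a\in Z$ of this leaf. Lemma~\ref{l:D}(iii) completes the proof of Claim~\ref{cl:return}.

The points $f^{n_i-m}y_i$ converge to $f^{-m}z\in Y\setminus Z$. By Claim~\ref{cl:return} and Lemma~\ref{l:D}(iii), we have $D(a,f^{n_i-m}y_i)<\eta$ for large $i$. Lemma~\ref{l:shadow}(ii) gives $D^u(x,y_i)<r$, a contradiction.
\end{proof}

\subsection{From equicontinuity to bounded volume}\label{ss:degree}

Let $X$ be an equicontinuous product set; it is coherent by Corollary~\ref{c:eqcoherent}. Let $\alpha$ be a center path from $x\in X$, and let $y\in W^s(x)\cap X$. A \emph{stable lift} of $\alpha$ at $y$ is a center path $\beta$ from $y$ such that $d^s(\alpha,\beta)$ is bounded.

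\begin{lemma}\label{l:lift}
The stable lift exists and is unique. If $d^s(x,y)$ and $D(x,y)$ are less than $r$, then $d^s(\alpha,\beta)\leq\kappa r$.
\end{lemma}

\begin{proof}
The notion is invariant by $f$, so we may assume both inequalities. If $\gamma$ is a center path from $y$ that is $r$-close to $\alpha$, then $[\alpha,\gamma]^s$ is a stable lift with the stated bound. Given two lifts $\beta,\beta'$, we may iterate so that $d^s(\beta,\beta')\leq r$. By uniqueness of links, they agree wherever $d^c(\beta,\beta')\leq r$. So the set where they agree is open and closed.
\end{proof}

Let $\deg(y,x)$ be the number of different endpoints of stable lifts at $y$ of center loops based at $x$. Then $\deg(x,x)=1$ and $\deg(fy,fx)=\deg(y,x)$. Lifting respects concatenation and reversal of paths. Therefore, for every $e\in L_x$, the lifts at $y$ of the paths from $x$ to $e$ also have exactly $\deg(y,x)$ different endpoints.

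\begin{proposition}\label{p:bounded}
If all proper attractors and repellers of an equicontinuous product set $X$ have bounded leaves, then so does $X$.
\end{proposition}

\begin{proof}
Fix $\delta>0$ so that all quantities $O(\delta)$ in this proof are less than $r$, and $D<r$ on pairs of points of $X$ at distance $O(\delta)$. For $x\in X$, let $E_x\subset L_x$ be the set of centers of $k(x)$ center balls of radius $r$ that cover $L_x$. If $d(x,x')=O(\delta)$, then every center path from $x$ is $O(r)$-close to a center path from $x'$ that ends in $E_{x'}$.

\begin{claim}\label{cl:degree}
If $x,x',y\in X$ satisfy $d(x,x')=O(\delta)$ and $d^s(x,y)=O(\delta)$, then
\[
\deg(y,x)\leq k(x')\deg([x',y]^s,x').
\]
In particular, $\deg(y,x)\leq k(y)$.
\end{claim}

Let $\alpha$ be a center loop at $x$, with stable lift $\beta$ at $y$. Choose a center path $\alpha'$ from $x'$ that is $O(r)$-close to $\alpha$ and ends in $E_{x'}$. Then $\beta'=[\alpha',\beta]^s$ is the stable lift of $\alpha'$ at $[x',y]^s$. So $\beta'(1)$ takes at most $k(x')\deg([x',y]^s,x')$ values. Since $\beta(1)\sim^u\beta'(1)$, we have $\beta(1)=[x,\beta'(1)]^s$, and the inequality follows. Taking $x'=y$ completes the proof of Claim~\ref{cl:degree}.

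Let $I$ be the set of $x\in X$ such that $\deg(\cdot,x)$ is unbounded on $W^s_\epsilon(x)\cap X$ for every $\epsilon>0$.

\begin{claim}\label{cl:empty}
The set $I$ is empty.
\end{claim}

The set $I$ is invariant, and $I\subset B(X)$ by Claim~\ref{cl:degree}. If $x\in I$, $d(x,x')\leq\delta$ and $x'\sim^ux$, then $[x',y]^s\to x'$ as $y\to x$, so Claim~\ref{cl:degree} gives $x'\in I$. Thus $I$ is saturated and contains $W^u_\delta(x)\cap X$ for each $x\in I$. Suppose that $I\neq\emptyset$. By Lemmas~\ref{l:closure} and~\ref{l:bad}, $A=\overline I$ is a proper attractor of $X$, so $k\leq k_0$ on $A$ for some $k_0$.

Take $x\in I$ and $y_i\in X$ with $d^s(x,y_i)\to0$ and $\deg(y_i,x)\to\infty$. By Claim~\ref{cl:degree}, $y_i\notin A$ for large $i$. By Lemma~\ref{l:attractor}(ii), there is a largest $n_i\geq0$ such that $d(f^{-j}y_i,A)\leq\delta$ for $0\leq j\leq n_i$. We may assume that the points $z_i=f^{-n_i}y_i$ converge to some $z$. Then $d(f^{-1}z,A)\geq\delta$, so $z\notin I$.

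Choose $a_i\in A$ with $d^s(z_i,a_i)\leq\kappa\delta$, using Lemma~\ref{l:attractor}(i). Apply Claim~\ref{cl:degree} twice, first with $x'=f^{n_i}a_i$ and then with $x'=z$:
\[
\deg(y_i,x)\leq k_0\deg(y_i,f^{n_i}a_i)=k_0\deg(z_i,a_i)\leq k_0\,k(z)\deg([z,z_i]^s,z).
\]
The last term is bounded, because $[z,z_i]^s\to z$ in $W^s(z)$ and $z\notin I$. This contradiction proves Claim~\ref{cl:empty}. The same holds for the degree defined with unstable lifts.

We finish by combining the two directions, as in~\cite{Ca}. Fix $x\in X$, and let $y\in X$ be near $x$. For each $e\in L_y$, choose a center path $\gamma$ from $y$ to $e$, and a center path $\alpha$ from $x$ that is $O(r)$-close to $\gamma$ and ends in $E_x$. Then $[\alpha,\gamma]^s$ is the stable lift of $\alpha$ at $[x,y]^s$, and $[\alpha,\gamma]^u$ is its unstable lift at $[x,y]^u$. By Claim~\ref{cl:empty}, the number of values taken by the triple
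\[
\big(\alpha(1),\ [\alpha(1),e]^s,\ [\alpha(1),e]^u\big)
\]
is bounded independently of $y$ near $x$. If $e,e'$ give the same triple, then $e\sim^ue'$ and $e\sim^se'$, so $d^c(e,e')=O(r)$ by~\eqref{e:plaque}. Thus $L_y$ is covered by a bounded number of center balls of radius $O(r)$. Hence $B(X)=\emptyset$.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{t:volume}]
Suppose that the product set $\Lambda$ does not have bounded leaves. Pass repeatedly to a proper attractor or repeller that does not have bounded leaves, as long as there is one. By Lemma~\ref{l:attractor}, the process stops. We obtain a product set $X$ that does not have bounded leaves, although all its proper attractors and repellers do. It is coherent by Proposition~\ref{p:coherent}, applied to $f$ and $f^{-1}$. It is then equicontinuous by Proposition~\ref{p:equicontinuous}, and Proposition~\ref{p:bounded} gives a contradiction.
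\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:coherence}]
By Theorem~\ref{t:volume}, $\Lambda$ is equicontinuous. Let $x\in L$, $y\in W^s(x)\cap\Lambda$ and $e\in L_y$. By Lemma~\ref{l:lift}, a center path from $y$ to $e$ has a stable lift at $x$. Its endpoint lies in $L\cap W^s(e)$, so $e\in W^s(L)$. The unstable case is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:pugh}]
Item (i) follows from Theorem~\ref{t:volume} and~\cite{Ep76}. Item (ii) follows from Theorem~\ref{t:bb}, since structural stability provides a homeomorphism between the center foliations of $f$ and of its perturbation. Bohnet~\cite{Bo} proved (iii) for uniformly compact center foliations, so it follows from (i).
\end{proof}

\section{A center lamination by circles of unbounded length}\label{s:example}

We prove Theorem~\ref{t:example} by combining Smale's horseshoe with the Smale--Williams solenoid. Let $\mathbb D\subset\mathbb C$ be the closed unit disc, and embed $\mathbb R/\mathbb Z\times\mathbb D\times[-1,1]$ in $\mathbb S^4$. Put
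\[
N_0=\mathbb R/\mathbb Z\times\mathbb D\times[-\tfrac35,-\tfrac25],\qquad
N_1=\mathbb R/\mathbb Z\times\mathbb D\times[\tfrac25,\tfrac35].
\]
For $m_0,m_1\in\{0,1\}$, define
\[
f(\theta,z,t)=\begin{cases}
\big(\theta,\ \tfrac1{10}e^{2\pi im_0\theta}z,\ 10t+5\big)&\text{on }N_0,\\[2pt]
\big(2\theta,\ \tfrac12e^{2\pi i\theta}+\tfrac1{10}e^{2\pi im_1\theta}z,\ 10t-5\big)&\text{on }N_1.
\end{cases}
\]
This is an orientation-preserving embedding of two thickened circles. Any two embeddings of a pair of circles in $\mathbb S^4$ are ambient isotopic. The only obstruction to matching the thickenings is one element of $\pi_1(SO(3))=\mathbb Z/2$ for each circle, and changing $m_j$ changes that element. So, for suitable $m_0,m_1$, the map $f$ extends to a $C^\infty$ diffeomorphism of $\mathbb S^4$.

\begin{proof}[Proof of Theorem~\ref{t:example}]
The set $\Lambda_0=\bigcap_{n\in\mathbb Z}f^n(N_0\cup N_1)$ lies in the interior of $N_0\cup N_1$, so it is locally maximal. Each of its points has an itinerary $\xi\in\{0,1\}^{\mathbb Z}$ and a sequence of angles satisfying $\theta_{n+1}=2^{\xi_n}\theta_n$. Conversely, any such data define exactly one point. The coordinate $t$ is determined by $(\xi_n)_{n\geq0}$, and
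\[
z=\frac12\sum_{n\geq1}10^{1-n}\,\xi_{-n}\,e^{2\pi i\theta_{-n}}\prod_{0<j<n}e^{2\pi im_{\xi_{-j}}\theta_{-j}}.
\]
Keeping $\xi$ fixed, move $\theta_0$ at unit speed and $\theta_{-n}$ at speed $2^{-(\xi_{-1}+\cdots+\xi_{-n})}$. This defines a continuous flow on $\Lambda_0$ that covers the rotation of the circle. The series can be differentiated term by term, so the orbits are $C^1$ curves tangent to a continuous line field $E^c$. They form an $f$-invariant lamination.

The differential of $f$ contracts the $z$-plane by $1/10$, expands the $t$-axis by $10$, and multiplies the $\theta$-component of a vector of $E^c$ by $1$ or $2$. Thus $\Lambda_0$ is partially hyperbolic, and we have a center lamination.

If $\xi$ has exactly $j<\infty$ ones in negative positions, then the points with itinerary $\xi$ form one circle, which winds $2^j$ times in the $\theta$-direction. Such circles are dense in $\Lambda_0$, as one sees by replacing the remote past of an itinerary by zeros. This proves the assertion about $\Lambda_0$.

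For $j\geq1$, let $\xi^{(j)}$ have ones exactly in the positions $j,2j,\ldots,j^2$. Let $\Sigma$ be the closure of the union of the shift orbits of these sequences. An element of $\Sigma$ is either a shift of some $\xi^{(j)}$ or has at most one non-zero entry. The points with itinerary in $\Sigma$ therefore form a compact invariant saturated set $\Lambda_1$ whose leaves are all circles. It contains circles winding $2^j$ times for every $j$.
\end{proof}

\end{document}
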